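\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\qfor}{\quad\text{for }}

\begin{document}

\title{On the iterated maximum modulus and Eremenko's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko conjectured that the escaping set of a transcendental entire function has no bounded components. We find the exact rate of growth up to which this is true in the Eremenko--Lyubich class. The conjecture holds, in a uniform form, whenever the iterated maximum modulus stays within a bounded number of steps of the iterated exponential function. This covers a large range of functions of infinite order, with no restriction on the orbits of the singular values. If the number of steps is allowed to tend to infinity, however slowly, then a component of the escaping set can be a single point.
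\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a transcendental entire function, with iterates $f^n$. Its \emph{escaping set} is
$$I(f)=\{z : f^n(z)\to\infty \text{ as } n\to\infty\}.$$
Eremenko \cite{E} proved that the closure of $I(f)$ has no bounded components, and conjectured that the same is true of $I(f)$. A survey of the work prompted by this conjecture is given in \cite{BR}.

Much of that work concerns the \emph{fast escaping set}
$$A(f)=\{z : \text{for some } \ell\in\N, \ |f^{n+\ell}(z)|\geq M^n(R,f) \text{ for all } n\in\N\},$$
which was introduced in \cite{BH}. Here $M(r,f)=\max_{|z|=r}|f(z)|$, we write $M^n(r,f)$ for the $n$th iterate of $r\mapsto M(r,f)$, and $R$ is any number with $M^n(R,f)\to\infty$. Rippon and Stallard \cite{RS05,RS12} showed that all components of $A(f)$ are unbounded, and that the conjecture holds if the set of points with $|f^n(z)|\geq M^n(R,f)$, for all $n$, is a spider's web. Sixsmith \cite{Sloops} studied the loops of these webs by means of a rate of escape, obtained by applying the inverse of $M^n$ to $|f^n(z)|$. For general entire functions the conjecture was disproved by Mart\'i-Pete, Rempe and Waterman \cite{MRW}; see also \cite{MRW2}.

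We consider the \emph{Eremenko--Lyubich class} $\B$, which consists of the transcendental entire functions whose critical and finite asymptotic values form a bounded set \cite{EL}. For $f\in\B$ the conjecture is known in two main cases. Rempe \cite{R07} proved it when the postsingular set is bounded. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher \cite{RRRS} proved it when $f$ has finite order, or is a composition of functions in $\B$ of finite order; see also \cite{Ba}. The proof in \cite{RRRS} joins each escaping point to infinity by a curve. This approach cannot be taken much further, because such curves need not exist when $\log\log M(r,f)=(\log r)^{1+o(1)}$; see \cite{RRRS,Br}. Whether the conjecture holds throughout $\B$ is recorded as an open problem in \cite{Rarc}.

We show that the growth up to which the conjecture holds in $\B$ is determined by the sequence $M^n(R,f)$, and lies far beyond finite order. We write $\exp^n$ and $\log^n$ for the $n$th iterates of $\exp$ and $\log$.

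\begin{theo}\label{Tpos}
Suppose that $f\in\B$, and that there exist $R,S>0$ such that $M^n(R,f)\to\infty$ and
\begin{equation}\label{cond}
M^n(R,f)\leq \exp^n(S), \qfor n\in\N.
\end{equation}
Then each point of $I(f)$ lies in an unbounded closed connected set on which $f^n\to\infty$ uniformly. In particular, every component of $I(f)$ is unbounded.
\end{theo}

Functions in $\B$ have lower order at least $1/2$. So (\ref{cond}) says that, up to a shift of the index, the rate of escape which defines $A(f)$ is the least possible in this class. The uniform conclusion of Theorem~\ref{Tpos} is known to fail for some functions in $\B$ with bounded postsingular set \cite{Rarc}. A version of the theorem for compositions is given in Section~\ref{Spos}.

\begin{corollary}\label{Corder}
Suppose that $f\in\B$ and that, for some $p\in\N$,
$$\log^{p+1}M(r,f)=O(\log^p r) \quad\text{as } r\to\infty.$$
Then every component of $I(f)$ is unbounded.
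\end{corollary}

The case $p=1$ is that of finite order. The case $p=2$ already includes the range of growth, mentioned above, in which curves to infinity cease to exist.

Our second result shows that (\ref{cond}) cannot be weakened at all.

\begin{theo}\label{Tsharp}
Suppose that $(S_n)_{n\in\N}$ is a real sequence which tends to $+\infty$. Then there exist $f\in\B$ and $R>0$ such that $M^n(R,f)\to\infty$,
$$M^n(R,f)\leq\exp^n(S_n), \qfor\text{all large } n,$$
and $I(f)$ has a component which is a single point.
\end{theo}

The threshold is also exact for pointwise bounds on $M(r,f)$. We call a non-decreasing function $\Phi:[1,\infty)\to[0,\infty)$ \emph{subcritical} if, for each $x\geq1$, there exists $S$ such that
$$(\exp\circ\,\Phi)^n(x)\leq\exp^n(S), \qfor n\geq 0.$$

\begin{theo}\label{Tpoint}
Suppose that $\Phi:[1,\infty)\to[0,\infty)$ is non-decreasing and is not subcritical. Then there exists $f\in\B$ such that
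$$\log\log M(r,f)\leq\Phi(\log r)+2(\log r)^{20}, \qfor\text{all large } r,$$
and $I(f)$ has a component which is a single point.
\end{theo}

For example, $\Phi$ may be any increasing function whose $p$th iterate is $\exp$, however large $p$ is. The exponent $20$ has no special significance.

\begin{corollary}\label{Ciff}
Suppose that $\Phi(x)/x^{20}$ is positive and non-decreasing on $[1,\infty)$. Then Eremenko's conjecture holds for every $f\in\B$ with $\log\log M(r,f)=O(\Phi(\log r))$ if and only if $\Phi$ is subcritical.
\end{corollary}

The proof of Theorem~\ref{Tpos} is short. It starts from the observation, used for the head-start condition in \cite{RRRS}, that nearby orbits in the same tracts separate at an iterated exponential rate. We compare this rate with $M^n$ over a whole orbit, rather than one step at a time. The examples take more work. They use a logarithmic singularity to unwind spiralling tracts. The use of a new tract at each step comes from \cite{Rarc}. From \cite{MRW} we take the idea of trapping a component of $I(f)$, by curves in an attracting basin, inside a set whose escaping points are totally disconnected.

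Section~\ref{Sback} contains background results, and Section~\ref{Spos} contains the proofs of Theorem~\ref{Tpos} and Corollary~\ref{Corder}. In Section~\ref{Stracts} we state a general existence theorem and define the tracts needed for it. We construct the function in Section~\ref{Sf}, and find a point component of its escaping set in Section~\ref{Spoint}. The remaining results are deduced in Section~\ref{Sproofs}.

\section{Background material}\label{Sback}
We write $B(a,r)$ for the open disc with centre $a$ and radius $r$, and
$$\HH_c=\{w:\re w>c\},\qquad \Sigma=\{\omega\neq0:|\Arg\omega|<3\pi/4\}.$$
Here $\Arg$, $\Log$ and $\sqrt{\ }$ denote principal branches. We use Koebe's theorem in the following form: if $g$ is univalent in $B(a,r)$ and omits the value $b$, then
\begin{equation}\label{koebe}
|g'(a)|\leq 4|g(a)-b|/r.
\end{equation}

Our first lemma is a version of the expansion property of the class $\B$. Put $\lambda(t)=40\log(1+t)$, for $t\geq0$.

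\begin{lemma}\label{Llog}
Suppose that $f=f_1\circ\cdots\circ f_d$, where each $f_j\in\B$. Then the following holds for all sufficiently large $L$. If $f(e^a)=e^b$ and $\re b\geq L$, then there is a continuous function $\psi$ on $\overline{\HH_L}$ such that $\psi(b)=a$ and
$$f(e^{\psi(w)})=e^w,\qquad |\psi(w)-\psi(w')|\leq\lambda^d(|w-w'|),\qfor w,w'\in\overline{\HH_L}.$$
\end{lemma}
\begin{proof}
Choose $\rho$ such that $B(0,e^\rho)$ contains $f_j(0)$ and the singular values of $f_j$, for each $j$. By \cite[Section 2]{EL}, each branch $\psi_j$ of $\log f_j^{-1}(e^w)$ is univalent in $\HH_\rho$ and satisfies $|\psi_j'(w)|\leq4\pi/(\re w-\rho)$. Suppose that $w$ and $w'$ have real part at least $\rho+1$, and put $t=|w-w'|$. Integration along the polygon with vertices $w$, $w+t$, $w'+t$, $w'$ gives
$$|\psi_j(w)-\psi_j(w')|\leq8\pi\log(1+t)+4\pi t/(1+t)\leq\lambda(t).$$
If $L\geq\rho+1$ and $e^L>M(e^{\rho+1},f_1\circ\cdots\circ f_j)$, for $1\leq j<d$, then we can compose these branches on $\overline{\HH_L}$, and the result follows.
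\end{proof}

\begin{lemma}\label{Lchord}
Suppose that $g$ is univalent in $\HH_1$ and that $a\in\HH_3$. Then each branch of $\log\big((g(w)-g(a))/(w-a)\big)$ has derivative of modulus at most $5$ in $\HH_2$.
\end{lemma}
\begin{proof}
The derivative is $g'(w)/(g(w)-g(a))-1/(w-a)$. If $|w-a|\geq1$, then the bound follows from (\ref{koebe}) in $B(w,1)$. It extends to $B(a,1)$ by the maximum principle.
\end{proof}

Approximation on a tract by Cauchy integrals is classical; see \cite[Section 7]{RRRS} and \cite{R14}. We prove the uniform version that we need.

\begin{lemma}\label{Lapprox}
There is an absolute constant $C_0$ with the following property. Suppose that $g:\Sigma\to\C$ is univalent and $g(\omega)\to\infty$ as $\omega\to\infty$. Then there is an entire function $U$ such that $|U(g(\omega))-e^\omega|\leq C_0$, for $\omega\in\Sigma$, and $|U|\leq C_0$ outside $g(\Sigma)$.
\end{lemma}
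\begin{proof}
Fix a smooth function $\kappa:\C\to[0,1]$, with bounded gradient, which is $1$ on $\Sigma+4$ and $0$ outside $\Sigma+2$. Its gradient is supported in
$$P=\{\omega:2\leq\re\omega+|\im\omega|\leq4\},$$
and $B(\omega,1)\subset\Sigma$ for $\omega\in P$. Define $U_1(g(\omega))=\kappa(\omega)e^\omega$, and $U_1=0$ outside $g(\Sigma)$. Then $U_1$ is smooth, because $g(\overline{\Sigma+2})$ is closed. Put
$$U_2(z)=\frac1\pi\int_\C\frac{\bar\partial U_1(t)}{z-t}\,dA(t).$$
After the substitution $t=g(\omega)$, the integral of the modulus of the integrand is at most an absolute constant times
$$\int_P|e^\omega|\frac{|g'(\omega)|}{|g(\omega)-z|}\,dA(\omega)\leq4\int_P\frac{e^{4-|\im\omega|}}{\min\{1,|\omega-g^{-1}(z)|\}}\,dA(\omega).$$
Here we have used (\ref{koebe}), and the minimum is taken to be $1$ if $z\notin g(\Sigma)$. Hence $|U_2|$ is bounded by an absolute constant. Since $\bar\partial U_2=\bar\partial U_1$, the function $U=U_1-U_2$ is entire. Finally, $|e^\omega|\leq e^4$ wherever $\kappa(\omega)\neq1$.
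\end{proof}

To recognise functions in $\B$ we use the following result of Sixsmith \cite{Schar}.

\begin{lemma}\label{LclassB}
Suppose that $f$ is a transcendental entire function and that $|zf'(z)/f(z)|$ is bounded away from zero on $\{z:|f(z)|>r\}$, for some $r$. Then $f\in\B$.
\end{lemma}

We also use the function $\erfc y=2\pi^{-1/2}\int_y^\infty e^{-t^2}dt$. It satisfies $\erfc y+\erfc(-y)=2$ and, in the half-plane $\re y\geq0$,
\begin{equation}\label{erfc}
|\erfc y|\leq|e^{-y^2}|,\qquad \erfc y\sim\frac{e^{-y^2}}{\sqrt\pi\,y}\quad\text{as } y\to\infty;
\end{equation}
see \cite[Chapter 7]{NIST}.

Finally, we need two facts from topology. If $E\subset\C$ is closed and the component of $E$ containing $z$ is bounded, then $z$ has a bounded open neighbourhood whose boundary does not meet $E$. In particular, a closed set which contains no non-degenerate continuum has topological dimension at most zero. The sum theorem \cite[Theorem II 2]{HW} then gives the following.

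\begin{lemma}\label{Lsum}
Suppose that $E_n\subset\C$, $n\in\N$, are closed sets, none of which contains a non-degenerate continuum. Then $\bigcup_nE_n$ has no connected subset with more than one point.
\end{lemma}

\section{Proofs of Theorem~\ref{Tpos} and Corollary~\ref{Corder}}\label{Spos}
Theorem~\ref{Tpos} is the case $d=1$ of the following result. The hypothesis is satisfied by every composition of $d$ functions in $\B$ of finite order.

\begin{theo}\label{Tcomp}
Suppose that $f=f_1\circ\cdots\circ f_d$, where each $f_j\in\B$. Suppose also that there exist $R,S>0$ such that $M^n(R,f)\to\infty$ and $M^n(R,f)\leq\exp^{dn}(S)$, for $n\in\N$. Then each point of $I(f)$ lies in an unbounded closed connected set on which $f^n\to\infty$ uniformly.
\end{theo}
\begin{proof}
Put $\mu(x)=\log M(e^x,f)$. Choose $L>0$ as in Lemma~\ref{Llog}, and so large that $\mu(x)\geq x$ for $x\geq L$. Define the non-decreasing function
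\begin{equation}\label{hdef}
h(x)=\sup_{n\geq0}\lambda^{dn}(\mu^n(x)),\qfor x\geq L.
\end{equation}
We first show that $h$ is finite. Given $x$, choose $a\in\N$ with $M^a(R,f)\geq e^x$. Then
$$\mu^n(x)\leq M^{n+a}(R,f)\leq\exp^{dn}(y),\quad\text{where } y=\max\{5,\exp^{da}(S)\}.$$
Since $\lambda(80e^t)\leq80t$, for $t\geq5$, we obtain $h(x)\leq80y$.

Now let $z\in I(f)$. Choose $k_0$ and points $z_k$ such that
$$e^{z_k}=f^k(z)\quad\text{and}\quad\re z_k>L+h(L),\qfor k\geq k_0.$$
Let $\psi_k$ be the function from Lemma~\ref{Llog} with $\psi_k(z_{k+1})=z_k$, and put
$$c_k=\inf\{x\geq L:x+h(x)\geq\re z_k\}.$$
Then $c_k\leq\re z_k$, and $c_k\to\infty$ because $h$ is finite.

Fix $n>k_0$. For $t\geq0$, set $w_n(t)=z_n+t$ and $w_k(t)=\psi_k(w_{k+1}(t))$, for $k_0\leq k<n$. We claim that these points are defined, and that
\begin{equation}\label{stay}
\re w_k(t)>L\quad\text{and}\quad\re w_k(t)\geq c_k,\qfor k_0\leq k\leq n.
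\end{equation}
This is clear for $k=n$. Suppose that it holds for the indices $k+1,\ldots,n$, and put $x=\max\{L,\re w_k(t)\}$. Since $f^{n-k}(e^{w_k(t)})=e^{w_n(t)}$, we have $t\leq\re w_n(t)\leq\mu^{n-k}(x)$. By Lemma~\ref{Llog},
$$|w_k(t)-z_k|\leq\lambda^{d(n-k)}(t)\leq h(x).$$
Hence $\re z_k\leq x+h(x)$. It follows that $x\neq L$, so $\re w_k(t)=x>L$ and $x\geq c_k$. This proves (\ref{stay}).

Consider the closed sets
$$E_n=\{w:|f^k(w)|\geq e^{c_k},\text{ for }k_0\leq k\leq n\},\qquad E=\bigcap_{n>k_0}E_n.$$
Then $z\in E$, and $f^n\to\infty$ uniformly on $E$. Suppose that the component of $E$ containing $z$ is bounded. Then $z$ has a bounded open neighbourhood $G$ with $\partial G\cap E=\emptyset$. By compactness, $\partial G\cap E_n=\emptyset$ for some $n$. For this $n$, the curve $t\mapsto\exp w_{k_0}(t)$ starts at $f^{k_0}(z)$. It is unbounded, since its image under $f^{n-k_0}$ is unbounded. So it meets $\partial f^{k_0}(G)$, which is contained in $f^{k_0}(\partial G)$. By (\ref{stay}), this gives a point of $\partial G\cap E_n$, which is a contradiction.
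\end{proof}

\begin{proof}[Proof of Corollary~\ref{Corder}]
Take $R$ large and put $y_n=\log^pM^n(R,f)$. There exists $C\geq1$ such that $y_{n+1}\leq\exp(Cy_n)$, and so $2Cy_{n+1}\leq\exp(2Cy_n)$, for $n\geq0$. Hence (\ref{cond}) holds with $S=\exp^p(2Cy_0)$.
\end{proof}

\section{A sequence of tracts}\label{Stracts}
Put $\nu(x)=\exp(x^{20})$. Theorems~\ref{Tsharp} and~\ref{Tpoint} are both consequences of the following result, whose proof occupies this section and the next two.

\begin{theo}\label{Tmain}
Suppose that $x_0$ is larger than a suitable absolute constant. Suppose that the real sequence $(x_s)_{s\geq0}$ and the integers $0<k_1<m_1<k_2<m_2<\cdots$ satisfy
\begin{gather}
x_{s+1}\geq\nu(x_s),\text{ for }s\geq0,\text{ with equality if }k_j\leq s<m_j\text{ for some }j,\label{X1}\\
x_{k_j}>\nu^{k_j}(j)\quad\text{and}\quad m_j\geq2x_{k_j},\qfor j\in\N.\label{X2}
\end{gather}
Then there exists $f\in\B$ such that $I(f)$ has a component which is a single point, and
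\begin{equation}\label{growth}
\log M(e^x,f)\leq x_{s+1}\exp(x^{10}),\qfor x_s\leq x<x_{s+1},\ s\geq0.
\end{equation}
\end{theo}

Here is an outline of the proof. The function $f$ has an asymptotic value $v$ with $\log|f^s(v)|$ close to $x_s$. At time $m_j$, the orbit of $v$ is at the centre of a tract which spirals many times. By (\ref{X2}), $v$ has gained on the points which lie ahead of it in the same tracts. So the spiral pulls back to one which winds around $v$, but whose inner end is far from the origin. We pull this back once more through a logarithmic singularity over $v$, which unwinds it. The outer end is then so far away that no orbit can reach it in the time available. The rest meets a fixed neighbourhood of infinity, one step later, only along very small pieces. An orbit which follows the inner end for every large $j$ is escaping, but is not joined to any other escaping orbit.

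We define the tracts in the logarithmic plane. For $s\geq0$ put
$$\eta_s=x_s^{-3},\qquad c_s=x_s+1+2^{-s-2}i,\qquad D_s=\{\zeta:\re\zeta>x_s,\ 0<\im\zeta<1/2\}.$$
There is a tract $V_s$ of \emph{level} $s$ for each $s\geq0$, and a further tract $W_j$ of level $m_j$ for each $j\in\N$. Each tract $T$ has a base point $c_T$ and a conformal isomorphism $\sigma_T:\Sigma\to T$, with $\sigma_T(1)=c_T$ and $\sigma_T(\omega)\to\infty$ as $\omega\to\infty$. The base point of $V_s$ is $c_s$.

If $s\notin\{m_1,m_2,\ldots\}$, then $V_s$ is the image of $\Sigma$ under
$$\sigma_{V_s}(\omega)=c_s+\eta_s\Log\frac{1+\omega}2.$$

If $s=m_j$, then $V_s$ and $W_j$ are interlocking spirals. Put $N_j=\lfloor x_s\rfloor$, $\delta=3\eta_s$, $a=c_s$ and $b=x_s^2+1+i\im c_s$. For $n\in\N$, let $P_n$ be the polygonal path with successive vertices
\begin{gather*}
b+n\delta-i(n-2)\delta,\qquad b+n\delta+in\delta,\qquad a-n\delta+in\delta,\\
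a-n\delta-in\delta,\qquad b+(n+2)\delta-in\delta.
\end{gather*}
Thus $P_n$ runs once anticlockwise around $[a,b]$ and ends where $P_{n+2}$ begins. The first two vertices of $P_1$ coincide. Consider the two arcs
$$[a,b+2\delta]\cup P_2\cup P_4\cup\cdots\cup P_{2N_j}\quad\text{and}\quad P_1\cup P_3\cup\cdots\cup P_{2N_j+1},$$
and continue the last edge of each horizontally to $+\infty$. Edges of these arcs which are not adjacent are at least $\delta$ apart in the maximum norm. Let $V_s$ and $W_j$, respectively, be the open $\eta_s$-neighbourhoods of the two arcs in this norm. They are disjoint Jordan domains in the Riemann sphere. Their base points are the initial points $a$ and $b+\delta+i\delta$ of the arcs, and this determines the maps $\sigma_T$.

A tract of level $s$ lies in $D_s$, and in the strip $|\im\zeta-2^{-s-2}|<2^{-s-4}$. Hence the tracts are pairwise disjoint. For a tract $T$ of level $s$ we define
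$$X_T=20x_{s+1},\qquad\tau_T=X_T(\sigma_T^{-1}-1),\qquad Z_T=\overline{B(c_T,\eta_s/2)},$$
and we abbreviate $Z_{V_s}$ to $Z_s$. Note that $\tau_T(T)=\Sigma-X_T$, which contains $\HH_0$.

\begin{lemma}\label{Ltracts}
Suppose that $T$ is a tract of level $s$.
\begin{enumerate}[(a)]
\item If $\zeta\in T$, then $|\tau_T(\zeta)|+2\leq x_{s+1}\exp((\re\zeta)^{10})$.
\item If $|w|\leq2x_{s+1}$, then $\tau_T^{-1}(w)\in Z_T$.
\item If $T=W_j$ and $c\in Z_s$, then there is a positive branch $\theta$ of $\arg(\zeta-c)$ on $W_j$ such that $\theta<\pi$ on $Z_{W_j}$, and $\theta(\zeta)>2\pi N_j$ if $\re\zeta>x_s^2+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) it is enough to show that $\log|\omega|\leq(\re\zeta)^9$, where $\omega=\sigma_T^{-1}(\zeta)$. If $T$ is not a spiral, then this is clear from the formula for $\sigma_T$. So suppose that $T$ is a spiral and that $|\omega|>1$. Put $x=(\re\zeta)^2+3$, and
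$$T'=\{t\in T:\re t<x\},\qquad T''=\{t\in T:\re t<x+1\}.$$
Then $T'$ is connected and contains $c_T$ and $\zeta$. For $1<r<|\omega|$, let $\gamma_r$ be the image under $\sigma_T$ of $\Sigma\cap\partial B(0,r)$. This crosscut separates $c_T$ from both $\zeta$ and $\infty$. So it meets $T'$, and it meets the arc which defines $T$. Whether or not $\gamma_r\subset T''$, it follows that $\gamma_r\cap T''$ has length at least $\eta_s$. By the Cauchy--Schwarz inequality,
$$\frac{\eta_s^2}r\leq\frac{3\pi}2\int_{\sigma_T^{-1}(\gamma_r\cap T'')}|\sigma_T'(t)|^2\,|dt|.$$
We integrate with respect to $r$. The area of $T''$ is at most $x+1$, and $\re\zeta>x_s$, so
$$\log|\omega|\leq5x_s^6(x+1)\leq(\re\zeta)^9.$$

Part (b) states that $\sigma_T$ maps $\overline{B(1,1/10)}$ into $Z_T$. Again this is clear unless $T$ is a spiral. In that case $c_T$ is at distance $\eta_s$ from $\partial T$, so $|\sigma_T'(1)|\leq4\eta_s$ by (\ref{koebe}). The growth theorem for univalent functions in $B(1,1)$ gives
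$$|\sigma_T(1+t)-c_T|\leq\frac{4\eta_s|t|}{(1-|t|)^2}\leq\frac{\eta_s}2,\qfor|t|\leq1/10.$$

For (c), number the edges of the arc which defines $W_j$ by $n=0,1,\ldots,4N_j+2$. They lie in turn above, to the left of, below and to the right of $c$, as do their $\eta_s$-neighbourhoods. So there is a branch $\theta$ with $n\pi/2<\theta<n\pi/2+\pi$ on the neighbourhood of edge $n$. The disc $Z_{W_j}$ lies in the first of these neighbourhoods, and only the last contains points with real part greater than $x_s^2+2$.
\end{proof}

\section{The function $f$}\label{Sf}
Put $\varepsilon=10^{-3}$. For each tract $T$ we apply Lemma~\ref{Lapprox} with $g(\omega)=\exp\sigma_T(\omega/X_T)$, and multiply the resulting function by $e^{-X_T}$. Let $u$ be the sum of all these functions. Each compact set meets only finitely many of the sets $\exp(T)$, and $C_0\sum_Te^{-X_T}\leq\varepsilon$ since $x_0$ is large. Hence $u$ is entire, and
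\begin{equation}\label{uest}
|u(e^\zeta)-e^{\tau_T(\zeta)}|\leq\varepsilon,\text{ for }\zeta\in T,\qquad|u(z)|\leq\varepsilon,\text{ for }z\notin\textstyle\bigcup_T\exp(T).
\end{equation}
For a parameter $v_0\in Z_0$, which is fixed in Lemma~\ref{Lv} below, we put $v=e^{v_0}$ and
$$f(z)=u(z)+Q(z)(v-u(z)),\quad\text{where } Q(z)=\tfrac12\erfc(z+x_0).$$
Since $|v|\leq e^{x_0+2}$, it follows from (\ref{erfc}) that
\begin{equation}\label{Qest}
(1+|v|)|Q(z)|\leq\varepsilon,\quad\text{if }|z|\leq1\text{ or }|\Arg z|\leq1/2.
\end{equation}
By (\ref{uest}) and (\ref{Qest}),
\begin{equation}\label{trap}
|f|<1/2\quad\text{on }\overline{B(0,1)}\text{ and on each }\partial\exp(T),
\end{equation}
and, for each tract $T$,
\begin{equation}\label{fest}
|f(e^\zeta)-e^{\tau_T(\zeta)}|\leq\varepsilon(2+|e^{\tau_T(\zeta)}|),\qfor\zeta\in T.
\end{equation}
In particular, $f$ is transcendental. By (\ref{fest}), there is an analytic function $F_T$ on $\HH_0$ such that
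\begin{equation}\label{Fdef}
f(\exp\tau_T^{-1}(w))=\exp F_T(w),\quad|F_T(w)-w|\leq\frac1{100},\quad|F_T'(w)-1|\leq\frac1{100\re w}.
\end{equation}
The last inequality is Cauchy's estimate. For $t\in\HH_1$, the map $w\mapsto t+w-F_T(w)$ is a contraction of $\overline{\HH_{1/2}}$. So $F_T$ has an analytic right inverse $F_T^{-1}$ on $\HH_1$, which moves points by at most $1/100$. We define
$$\chi_T=\tau_T^{-1}\circ F_T^{-1}:\HH_1\to T,$$
and we abbreviate $\chi_{V_s}$ to $\chi_s$. Then $\chi_T$ is univalent, $\chi_T(w)$ is jointly continuous in $w$ and $v_0$, and
$$f(\exp\chi_T(w))=e^w.$$
Since $T$ lies in a strip of height $1/2$, we have by (\ref{koebe}) that
\begin{equation}\label{contract}
|\chi_T'(w)|\leq1,\qfor w\in\HH_3.
\end{equation}

\begin{lemma}\label{LinB}
The function $f$ belongs to $\B$ and satisfies (\ref{growth}). Moreover,
\begin{equation}\label{orbit}
\log M(\exp(x_s^2),f)\leq x_{s+1}^2,\qfor s\geq0.
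\end{equation}
\end{lemma}
\begin{proof}
Suppose that $|z|=e^x$, where $x_s\leq x<x_{s+1}$. If $z=e^\zeta$ with $\zeta$ in a tract $T$, then $T$ has level at most $s$, and $\log|f(z)|\leq|\tau_T(\zeta)|+2$ by (\ref{fest}). So Lemma~\ref{Ltracts}(a) applies. Otherwise $|u(z)|\leq\varepsilon$ and $|Q(z)|\leq1+\exp(|z+x_0|^2)$, and so $\log|f(z)|\leq5e^{2x}$. This proves (\ref{growth}). We obtain (\ref{orbit}) by taking $x=x_s^2$ and using (\ref{X1}).

To apply Lemma~\ref{LclassB}, suppose that $|f(z)|$ is large. If $z=e^\zeta$ with $\zeta\in T$, then $\re\tau_T(\zeta)>3$ by (\ref{fest}), and so $|\tau_T'(\zeta)|\geq1$ by (\ref{koebe}). Hence
$$|zf'(z)/f(z)|=|F_T'(\tau_T(\zeta))\,\tau_T'(\zeta)|\geq1/2.$$
Otherwise $|Q(z)|$ is large. By (\ref{erfc}), the point $y=z+x_0$ is then large, $\re(y^2)<0$, and $Q'(z)/Q(z)=-(2+o(1))y$. The disc $B(z,1)$ therefore does not meet the sector which contains the sets $\exp(T)$, and so $|u'(z)|\leq\varepsilon$. Since $f'=u'(1-Q)+Q'(v-u)$, we obtain $f'(z)/f(z)=-(2+o(1))y$. So $|zf'(z)/f(z)|\geq1/2$ in this case too.
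\end{proof}

\begin{lemma}\label{Lchi}
The following hold for $s\geq0$.
\begin{enumerate}[(a)]
\item If $T$ has level $s$, $w\in\HH_1$ and $|w|\leq2x_{s+1}-1$, then $\chi_T(w)\in Z_T$.
\item If $\re w\geq x_{s+1}^2$, then $\re\chi_s(w)\geq x_s^2$ and $\re w\leq\nu(\re\chi_s(w))$.
\item If $k_j\leq s<m_j$ and $w\in D_{s+1}$, then $|\Arg\chi_s'(w)|\leq5/x_{s+1}$. If also $\re w\leq x_{s+1}^{21}$, then $\re\chi_s(w)\leq x_s^{21}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{Ltracts}(b). For (b), put $\zeta=\chi_s(w)$. By Lemma~\ref{Ltracts}(a), $\re w\leq x_{s+1}\exp((\re\zeta)^{10})$. Hence
$$(\re\zeta)^{10}\geq\tfrac12\log\re w\geq\log x_{s+1}\geq x_s^{20},$$
which gives both inequalities. In (c), the tract $V_s$ is not a spiral, and so
\begin{equation}\label{straight}
\chi_s(w)=c_s+\eta_s\Log\left(1+\frac{F_{V_s}^{-1}(w)}{40x_{s+1}}\right).
\end{equation}
The first claim follows by differentiating and using (\ref{Fdef}). The second follows because $\log x_{s+1}=x_s^{20}$, by (\ref{X1}).
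\end{proof}

We now choose the parameter so that the orbit of $v$ passes close to the base points of the tracts $V_s$.

\begin{lemma}\label{Lv}
We can choose $v_0\in Z_0$ so that there are points $v_s\in Z_s$, $s\in\N$, with $\chi_s(v_{s+1})=v_s$, for $s\geq0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lchi}(a), $\chi_s(Z_{s+1})\subset Z_s$ for every value of the parameter. So, for each $n$, the map $v_0\mapsto\chi_0\circ\cdots\circ\chi_{n-1}(c_n)$ is a continuous self-map of the closed disc $Z_0$. By Brouwer's theorem it has a fixed point. This gives points $v_s^{(n)}\in Z_s$, $0\leq s\leq n$, which satisfy the required equations for $s<n$, with parameter $v_0^{(n)}$. We pass to a subsequence along which $v_s^{(n)}$ converges for every $s$, and use the joint continuity of $\chi_s$.
\end{proof}

From now on $f$ is fixed, and implied constants may depend on $f$. The last lemma of this section describes a logarithmic singularity over $v$.

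\begin{lemma}\label{LPi}
There exist $Y>0$ and an analytic function $\Pi$ on $\{t:\im t>Y\}$ such that $f(\exp\Pi(t))=v+e^t$ and
$$\re\Pi(t)=\tfrac12\log|t|+O(1),\qquad0<\im\Pi(t)<\pi,\qquad|\Pi'(t)|\leq2/|t|.$$
\end{lemma}
\begin{proof}
For $\im w>0$, put $z(w)=-x_0+i\sqrt w$. This point is in the second quadrant, so $|u(z(w))|\leq\varepsilon$. We have $f-v=(1-Q)(u-v)$, and $1-Q(z(w))=\frac12\erfc(-i\sqrt w)$. By (\ref{erfc}),
$$f(z(w))-v=\exp\big(w-\tfrac12\Log w+H(w)\big),$$
where $H$ is analytic and bounded in a half-plane $\im w>Y_0$. Take $Y_1$ large and put $Y=Y_1+\sup|H|$. If $\im t>Y$, then by Cauchy's estimate
$$w\mapsto t+\tfrac12\Log w-H(w)$$
is a contraction of $\{w:\im w\geq Y_1\}$, with constant $1/2$. Its fixed point $w(t)$ is analytic in $t$, and satisfies $|w'(t)|\leq2$ and $|t|/2\leq|w(t)|\leq2|t|$. Since $|z(w)|\geq|w|^{1/2}$, the function $\Pi(t)=\Log z(w(t))$ has the stated properties.
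\end{proof}

\section{A point component of $I(f)$}\label{Spoint}
In this section we complete the proof of Theorem~\ref{Tmain}. Put
$$\Psi_j=\chi_0\circ\chi_1\circ\cdots\circ\chi_{m_j-1}\quad\text{and}\quad Y_j=x_{k_j}^{22}.$$
Then $\Psi_j$ is a univalent map from $\HH_1$ into $V_0$, and $\Psi_j(v_{m_j})=v_0$. Since $v_{m_j}\notin W_j$, the function $\exp\Psi_j-v$ has no zeros in $W_j$. The next lemma describes how its logarithm unwinds $W_j$. It is important that $Y_j$ is very much smaller than $N_j$.

\begin{lemma}\label{Lunwind}
Write $k=k_j$ and $m=m_j$. There is a branch $\Lambda_j$ of $\log(\exp\Psi_j-v)$ on $W_j$ such that the following hold for $\zeta\in W_j$.
\begin{enumerate}[(a)]
\item We have $\im\Lambda_j(\zeta)\geq Y_j$. If $\re\zeta>x_m^2+2$, then $\im\Lambda_j(\zeta)\geq N_j$.
\item If $\re\zeta\leq x_m^2+2$, then $\re\Psi_j(\zeta)\leq2x_k^{21}$.
\item If $\zeta\in Z_{W_j}$, then $|\Lambda_j(\zeta)|\leq4Y_j$, and $\log|f^s(\exp\Psi_j(\zeta))|>j$ for $0\leq s\leq m$.
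\end{enumerate}
\end{lemma}
\begin{proof}
Put $G=\chi_0\circ\cdots\circ\chi_{k-1}$, so that $G(v_k)=v_0$. For $\zeta\in W_j$, put $\zeta_m=\zeta$ and $\zeta_s=\chi_s(\zeta_{s+1})$, for $0\leq s<m$. Then $\zeta_s\in D_s$, and
\begin{equation}\label{factors}
\frac{\exp\Psi_j(\zeta)-v}{\zeta-v_m}=\frac{e^{\zeta_0}-e^{v_0}}{\zeta_0-v_0}\cdot\frac{G(\zeta_k)-G(v_k)}{\zeta_k-v_k}\cdot\prod_{s=k}^{m-1}\frac{\chi_s(\zeta_{s+1})-\chi_s(v_{s+1})}{\zeta_{s+1}-v_{s+1}}.
\end{equation}
We estimate the variation of the argument of each factor. The first factor is the mean of $\exp$ over a segment in $D_0$, so its argument lies between $0$ and $1/2$. In the same way, by Lemma~\ref{Lchi}(c), the argument of the product is at most $\sum_s5/x_{s+1}\leq1$ in modulus.

For the middle factor, let $\phi(w)$ be a branch of $\arg\big((G(w)-v_0)/(w-v_k)\big)$ on $\HH_1$. By Lemma~\ref{Lchord}, $\phi$ varies by at most $5x_k^2$ on the part of $D_k$ where $\re w\leq x_k^2$. On the part where $\re w\geq x_k^2$, we have $\re G(w)\geq x_0^2$ by Lemma~\ref{Lchi}(b). So both $G(w)-v_0$ and $w-v_k$ have positive real part there, and $\phi$ varies by at most $2\pi$.

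Let $\theta$ be the branch of $\arg(\zeta-v_m)$ from Lemma~\ref{Ltracts}(c). We have shown that, for any branch $\Lambda_j$, the function $\im\Lambda_j-\theta$ varies by at most $6x_k^2$ on $W_j$. Choose the branch whose imaginary part at the base point of $W_j$ lies in $[2Y_j,2Y_j+2\pi)$. Then
\begin{equation}\label{imLambda}
Y_j+\theta\leq\im\Lambda_j\leq3Y_j-\pi+\theta\quad\text{on }W_j,
\end{equation}
and (a) follows from Lemma~\ref{Ltracts}(c).

Suppose that $\re\zeta\leq x_m^2+2$. Repeated use of Lemma~\ref{Lchi}(c) gives $\re\zeta_k\leq x_k^{21}$. By (\ref{contract}), $|\zeta_0-v_0|\leq|\zeta_k-v_k|\leq x_k^{21}$. This proves (b).

Finally suppose that $\zeta\in Z_{W_j}$, so that $x_m^2\leq\re\zeta\leq x_m^2+2$. By Lemma~\ref{Lchi}(b), $\re\zeta_s\geq x_s^2$ for $0\leq s\leq m$. With (b), this gives $0\leq\re\Lambda_j(\zeta)\leq Y_j$. Hence $|\Lambda_j(\zeta)|\leq4Y_j$, by (\ref{imLambda}). Now $\log|f^s(\exp\Psi_j(\zeta))|=\re\zeta_s$. If $s\geq k$, then $\re\zeta_s>x_k>j$. If $s<k$, then by (\ref{X2}) and Lemma~\ref{Lchi}(b),
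$$\nu^k(j)<x_k\leq\re\zeta_k\leq\nu^{k-s}(\re\zeta_s)\leq\nu^k(\re\zeta_s),$$
and again $\re\zeta_s>j$.
\end{proof}

For large $j$, Lemmas~\ref{LPi} and~\ref{Lunwind}(a) show that $\Pi\circ\Lambda_j$ is defined on $W_j$ and takes values in $\HH_3$. We now use $\chi_0$ repeatedly to join consecutive spirals.

\begin{lemma}\label{Ljoin}
For each large $j$ there is an integer $n_j$, with $1\leq n_j\leq\log Y_j$, such that the map
$$\Theta_j=\chi_{W_{j-1}}\circ\chi_0^{n_j}\circ\Pi\circ\Lambda_j:W_j\to W_{j-1}$$
satisfies $\Theta_j(Z_{W_j})\subset Z_{W_{j-1}}$. Moreover, the infimum of $\re\chi_0^n(\Pi(\Lambda_j(\zeta)))$, over $\zeta\in Z_{W_j}$ and $0\leq n\leq n_j$, tends to infinity with $j$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{LPi} and~\ref{Lunwind}, the set $\Pi(\Lambda_j(Z_{W_j}))$ has diameter $O(1)$, and the real parts of its points are $\frac12\log Y_j+O(1)$. Let $w$ be one of these points, and put $x=x_{m_{j-1}}$. Since $k_j>m_{j-1}$, we have $x<\re w\leq\log Y_j$ for large $j$. By (\ref{straight}), which holds for $s=0$,
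$$\re\chi_0(t)=\eta_0\log\re t+O(1)\quad\text{as }\re t\to\infty,\ 0<\im t<\pi.$$
So the real part of $\chi_0^n(w)$ decreases by at least $1$ at each step for as long as it exceeds $x$. Let $n_j$ be the least $n$ for which it is at most $x$. Then $1\leq n_j\leq\log Y_j$, and
$$\re\chi_0^n(w)\geq\eta_0\log x-O(1),\qfor0\leq n\leq n_j.$$
By (\ref{contract}), the sets $\chi_0^n(\Pi(\Lambda_j(Z_{W_j})))$ all have diameter $O(1)$. This proves the last statement. It also shows that, for $n=n_j$, the points of this set have modulus at most $x+O(1)$. The inclusion now follows from Lemma~\ref{Lchi}(a).
\end{proof}

Fix $J$ such that Lemma~\ref{Ljoin} applies for $j>J$. Let $\Xi_J$ be the identity map, let $t_J=0$ and, for $j>J$, put
$$\Xi_j=\Theta_{J+1}\circ\cdots\circ\Theta_j:W_j\to W_J,\qquad\ell_j=t_{j-1}+n_j+1,\qquad t_j=\ell_j+m_j+1.$$
If $\zeta\in W_j$ and $z=\exp\Xi_j(\zeta)$, then
\begin{equation}\label{times}
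f^{\ell_j}(z)=\exp\Pi(\Lambda_j(\zeta)),\qquad f^{\ell_j+1}(z)=\exp\Psi_j(\zeta),\qquad f^{t_j}(z)=e^\zeta.
\end{equation}
Since $j\leq k_j\leq\log x_{k_j}$, we have by (\ref{X2}) that, for large $j$,
\begin{equation}\label{ell}
\ell_j\leq j(k_j+2+\log Y_j)\leq25(\log x_{k_j})^2\leq m_j/2.
\end{equation}

The compact sets $\exp\Xi_j(Z_{W_j})$ are nested, so they have a common point $z_*$. Lemma~\ref{Ljoin} gives a lower bound for $|f^n(z_*)|$ when $t_{j-1}<n\leq\ell_j$, and Lemma~\ref{Lunwind}(c) gives one when $\ell_j<n\leq t_j$. Both bounds tend to infinity with $j$. Hence $z_*\in I(f)$.

Let $\Omega$ be the set of points whose orbit enters $B(0,1)$. By (\ref{trap}), $\Omega$ is open and completely invariant, does not meet $I(f)$, and contains $\partial\exp(W_j)$ for each $j$. Let $K$ be the component of $\C\setminus\Omega$ which contains $z_*$. Then $K$ is closed, and contains the component of $I(f)$ to which $z_*$ belongs.

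\begin{lemma}\label{LK}
For $j>J$ we have $K\subset\exp\Xi_j(W_j)$.
\end{lemma}
\begin{proof}
The connected set $f^{t_j}(K)$ meets $\exp(W_j)$ and does not meet its boundary, so it lies in $\exp(W_j)$. The set $K\cap\exp\Xi_j(W_j)$ is open in $K$ and contains $z_*$. By (\ref{times}), it is the set of $z\in K$ such that $z=\exp\Xi_j(\Log f^{t_j}(z))$. So it is also closed in $K$.
\end{proof}

\begin{lemma}\label{Lnocont}
For each $n\in\N$, the closed set
$$E_n=\{z\in K:|f^p(z)|\geq2|v|,\text{ for }p\geq n\}$$
contains no non-degenerate continuum.
\end{lemma}
\begin{proof}
Suppose that $\Gamma\subset E_n$ is a continuum. By Lemma~\ref{LK}, $\Gamma=\exp\Xi_j(\Gamma_j)$, where $\Gamma_j=\Log f^{t_j}(\Gamma)$ is a continuum in $W_j$. We take $j$ large, and write $k=k_j$ and $m=m_j$.

We first show that $\Gamma_j$ does not reach the outer end of the spiral. Choose $a\in\N$, independent of $j$, such that $\log|z|\leq x_a^2$ on $\Gamma$. By (\ref{orbit}) and (\ref{ell}),
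$$\log|f^{\ell_j}(z)|\leq x_{a+\ell_j}^2\leq x_{m-1}^2,\qfor z\in\Gamma.$$
If some $\zeta\in\Gamma_j$ had $\re\zeta>x_m^2+2$, then by Lemma~\ref{LPi}, Lemma~\ref{Lunwind}(a) and (\ref{times}) the corresponding point $z\in\Gamma$ would satisfy
$$\log|f^{\ell_j}(z)|\geq\tfrac12\log N_j-O(1)\geq\tfrac12x_{m-1}^{20}-O(1),$$
which is impossible. So Lemma~\ref{Lunwind}(b) applies on $\Gamma_j$, and $\Psi_j(\Gamma_j)$ has diameter $O(x_k^{21})$.

Since $\ell_j+1\geq n$, we have $|\exp\Psi_j|\geq2|v|$ on $\Gamma_j$, by (\ref{times}). Hence the function
$$\Lambda_j-\Psi_j-\Log(1-v\exp(-\Psi_j))$$
is continuous on $\Gamma_j$. Its values lie in $2\pi i\mathbb{Z}$, so it is constant. Therefore $\Lambda_j(\Gamma_j)$ also has diameter $O(x_k^{21})$. This set lies in the half-plane $\im t\geq Y_j$, where $|\Pi'|\leq2/Y_j$. So $\Pi(\Lambda_j(\Gamma_j))$ has diameter $O(1/x_k)$. As it lies in $\HH_3$, its diameter in the hyperbolic metric of $\HH_1$ tends to zero as $j\to\infty$.

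Finally, $\Log\Gamma$ is the image of $\Pi(\Lambda_j(\Gamma_j))$ under $\Xi_{j-1}\circ\chi_{W_{j-1}}\circ\chi_0^{n_j}$, which is an analytic self-map of $\HH_1$. By the Schwarz--Pick lemma, $\Log\Gamma$ has hyperbolic diameter zero, and so $\Gamma$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
By Lemma~\ref{LinB}, $f$ is in $\B$ and satisfies (\ref{growth}). The component of $I(f)$ which contains $z_*$ lies in $K\cap I(f)$, and so in $\bigcup_nE_n$. By Lemmas~\ref{Lnocont} and~\ref{Lsum}, this component is $\{z_*\}$.
\end{proof}

\section{Proofs of Theorem~\ref{Tsharp}, Theorem~\ref{Tpoint} and Corollary~\ref{Ciff}}\label{Sproofs}
It remains to choose the sequences in Theorem~\ref{Tmain}. If $y\geq21$, then $\nu(y)^{21}\leq\exp(y^{21})$, and so
\begin{equation}\label{nuexp}
(\nu^n(y))^{21}\leq\exp^n(y^{21}),\qfor n\geq0,\ y\geq21.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Tsharp}]
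Fix a large $x_0$ and put $k_0=m_0=0$. For $j=1,2,\ldots$, choose $k_j>m_{j-1}$ such that
$$S_n\geq\exp((x_0+j)^{21}),\qfor n\geq k_j,$$
and then choose $m_j>k_j$ with $m_j\geq2\nu^{k_j}(x_0+j)$. Put
$$x_s=\nu^s(x_0+j),\qfor k_j\leq s<k_{j+1},\ j\geq0.$$
Then (\ref{X1}) and (\ref{X2}) hold. Let $f$ be the function constructed above, and put $R=\exp(x_0^2)$. Since $R\geq|v|$ and $f^n(v)=e^{v_n}\to\infty$, we have $M^n(R,f)\to\infty$. If $j\geq1$ and $k_j\leq n<k_{j+1}$, then by (\ref{orbit}) and (\ref{nuexp}),
\[
M^n(R,f)\leq\exp(x_n^2)\leq\exp^{n+1}((x_0+j)^{21})\leq\exp^n(S_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tpoint}]
Put $\mu=\exp\circ\,\Phi$. There exists $x_*\geq1$ such that no $S$ satisfies $\mu^n(x_*)\leq\exp^n(S)$ for all $n\geq0$. Fix a large $x_0\geq x_*$, and put $m_0=0$.

Suppose that $x_s$ is defined for $s\leq m_{j-1}$, and write $t=m_{j-1}$. By (\ref{nuexp}), there exists $S\geq x_*$ such that $\nu^{t+n}(j)\leq\exp^n(S)$, for $n\geq0$. Choose $n\geq1$ with $\mu^n(x_*)>\exp^n(S)$. Put $k_j=t+n$ and
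$$x_{s+1}=\max\{\nu(x_s),\mu(x_s)\},\qfor t\leq s<k_j.$$
Then $x_{k_j}\geq\mu^n(x_*)>\nu^{k_j}(j)$. Now choose $m_j>k_j$ with $m_j\geq2x_{k_j}$, and put $x_{s+1}=\nu(x_s)$, for $k_j\leq s<m_j$.

These sequences satisfy (\ref{X1}) and (\ref{X2}). Let $f$ be given by Theorem~\ref{Tmain}. If $x_s\leq x<x_{s+1}$, then by (\ref{growth}),
\[
\log\log M(e^x,f)\leq\max\{x_s^{20},\Phi(x_s)\}+x^{10}\leq\Phi(x)+2x^{20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Ciff}]
If $\Phi$ is not subcritical, then Theorem~\ref{Tpoint} gives a counterexample, since $x^{20}=O(\Phi(x))$. Suppose that $\Phi$ is subcritical, that $f\in\B$, and that $\log M(e^x,f)\leq\exp(C\Phi(x))$ for large $x$, where $C\geq1$. Since $\Phi(2Cx)\geq2C\Phi(x)$, we have
$$2C\log M(e^x,f)\leq\exp\Phi(2Cx),\qfor\text{all large }x.$$
So, for a fixed large $x$, there exists $S$ such that
$$2C\log M^n(e^x,f)\leq(\exp\circ\,\Phi)^n(2Cx)\leq\exp^n(S),\qfor n\in\N.$$
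Hence (\ref{cond}) holds, with $e^x$ and $e^S$ in place of $R$ and $S$, and Theorem~\ref{Tpos} applies.
\end{proof}

\begin{remark}
In our examples the asymptotic value $v$ escapes. This is consistent with \cite{R07}, by which any counterexample in $\B$ has an unbounded postsingular set. Theorem~\ref{Tpos} applies, in particular, to functions with finitely many singular values. Our construction does not give a finite singular set, and we leave open whether the threshold is the same for that smaller class.
\end{remark}

\end{document}
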